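\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\SP}{{\mathbb{S}}}
\newcommand{\cG}{{\mathcal{G}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\Mbar}{{\overline{\mathcal{M}}}}
\newcommand{\Ham}{{\mathit{Ham}}}
\newcommand{\tHam}{{\widetilde{\mathit{Ham}}}}
\newcommand{\Symp}{{\mathit{Symp}}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\head}[1]{\medskip\noindent{\sc #1:}}

\begin{document}

\title{Symplectic Quasi-States without Semi-Simplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Entov and Polterovich constructed non-linear symplectic quasi-states
and Calabi quasi-morphisms by means of Floer theory, assuming that
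the quantum homology contains a field as a direct summand. We give a
second construction, which uses no Floer theory. It combines
Gromov--Witten invariants of higher genus with the Hahn--Banach
theorem. It recovers their existence theorem, and in every even
dimension greater than two it applies to manifolds whose quantum
homology has no field summand for any bulk deformation. In
particular, every ruled symplectic four-manifold carries a non-linear
symplectic quasi-state and a non-trivial stable quasi-morphism.
\end{abstract}

\section{Symplectic quasi-states and stable quasi-morphisms}
\label{sec-intro}

\head{Symplectic quasi-states} Let $(M^{2n},\omega)$ be a closed
connected symplectic manifold. A {\it symplectic quasi-state} is a
monotone functional $\zeta:C(M)\to\R$ with $\zeta(1)=1$ which is
linear on the span of any two Poisson-commuting smooth functions. It
has the {\it vanishing property} if $\zeta(F)=0$ whenever the support
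of $F$ can be displaced by a Hamiltonian diffeomorphism. It has the
{\it invariance property} if it is preserved by $\Symp_0(M)$. A
partition of unity shows that a quasi-state which vanishes on all
functions with small support is not linear.

Entov and Polterovich \cite{EP1,EP2,EP3} obtained such functionals
from spectral invariants in Floer theory when the quantum homology of
$M$ is semi-simple. McDuff observed that one field summand is enough
(see \cite{EP3}). Usher \cite{Us} and Fukaya--Oh--Ohta--Ono
\cite{FOOO} showed that the summand may be taken in any bulk
deformation of the quantum homology. We call a manifold with such a
summand {\it field-split}. Examples are all toric manifolds and all
one point blow-ups \cite{Us}, and all flag varieties \cite{LLYZ}.

It was pointed out in \cite{EP3} that no other source of non-linear
symplectic quasi-states was available in dimension greater than two,
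and that outside its range the existence problem was open. Quasi-states
can be passed to certain symplectic quotients \cite{Bo}, but the
starting point there is again Floer theory. Dickstein and Zapolsky
\cite{DZ} proved that the soft construction of Aarnes gives no
examples in these dimensions. In this paper we give a different
construction, which reaches manifolds that are not field-split.

\head{Stable quasi-morphisms} Write $\phi_F\in\tHam(M)$ for the
element generated by a Hamiltonian $F=F_t$, $t\in[0,1]$, and put
$\vol(M)=\int_M\omega^n$. A function $\mu$ on a group is a {\it
homogeneous quasi-morphism} if $\mu(x^k)=k\mu(x)$ for $k\in\Z$ and its
{\it defect} $\sup|\mu(xy)-\mu(x)-\mu(y)|$ is finite. Such a function
is conjugation invariant and is additive on commuting elements. On
$\tHam(M)$ it is called {\it stable} if
$$\mu(\phi_G)-\mu(\phi_F)\leq \vol(M)\int_0^1\max_M(F_t-G_t)\,dt$$
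for all Hamiltonians with zero mean. In particular it is then
Lipschitz in Hofer's metric. We say that $\mu$ is {\it Calabi on} an
open set $U$ if $\mu(\phi_F)=\int_0^1\int_MF_t\,\omega^n dt$ for all
$F$ supported in $U$. A {\it Calabi quasi-morphism} has this property
on every displaceable set. We call $\mu$ {\it locally Calabi} if it
has this property on some neighborhood of each point.

\begin{thm}\label{thm-main}
Let $X$ be a field-split closed symplectic manifold, and let $\Sigma$
be a closed surface of any genus with an area form. Assume that a
finite cover of $M$ is symplectomorphic to $\Sigma\times X$. Then:

\medskip\noindent
(A) $M$ admits a symplectic quasi-state with the vanishing and the
invariance properties.

\medskip\noindent
(B) $\tHam(M)$ admits a stable, locally Calabi, homogeneous
quasi-morphism $\mu$. The formula
\begin{equation}\label{eq-zeta-mu}
\zeta_\mu(F)=\frac{\int_MF\omega^n-\mu(\phi_F)}{\vol(M)}
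\end{equation}
defines a non-linear symplectic quasi-state, and for some constant $D$
\begin{equation}\label{eq-pb}
|\zeta_\mu(F+G)-\zeta_\mu(F)-\zeta_\mu(G)|\leq
\sqrt{2D\max|\{F,G\}|}\qquad\forall F,G\in C^\infty(M).
\end{equation}

\medskip\noindent
If $\Sigma$ has genus at least two, it suffices that the cover be
deformation equivalent to $\Sigma\times X$.
\end{thm}

When $\Sigma$ has positive genus, $\Sigma\times X$ is never
field-split (Proposition~\ref{prop-nofield}). Thus a field summand is
not necessary for quasi-states, nor for stable quasi-morphisms, nor
for the Poisson bracket inequality \eqref{eq-pb} of \cite{EPZ}. In
dimension four a single sphere suffices.

\begin{cor}\label{cor-four}
Conclusions (A) and (B) hold for every closed symplectic
four-manifold which contains an embedded symplectic sphere of
self-intersection at least $-1$. In particular, they hold for all
ruled symplectic four-manifolds.
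\end{cor}

Both statements are derived from a general criterion,
Theorem~\ref{thm-criterion}. Its hypothesis is that, for the closed
surface $S_g$ of each genus $g\geq2$, the product $S_g\times M$ has a
non-zero Gromov--Witten invariant in a class of degree $N>0$ over
$S_g$, with genus and area bounded linearly in $g$. Field-split
manifolds satisfy this with $N=1$, and then the criterion produces a
stable Calabi quasi-morphism. The new examples come from $N>1$, and
ultimately from Taubes' curves in $S_g\times\Sigma$.

There are two limitations. For $N>1$ we do not prove that $\mu$ is
Calabi on every displaceable set, and the quasi-state in (A) is
obtained as a limit of quasi-states as in (B). Further, we do not
settle the existence problem for all closed manifolds. For instance,
if $c_1(M)=0$ and $n\geq2$, the curves we need have negative expected
dimension.

\head{Related work} Holomorphic sections were used to bound the
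curvature of Hamiltonian connections by Polterovich \cite{Po} and
Entov \cite{En1}. Entov \cite{En2} related commutator length in
$\tHam$ to sections over surfaces of higher genus and to powers of the
quantum Euler class; this is the closest predecessor of our case
$N=1$. Our use of the Hahn--Banach theorem is a one-sided variant of
Bavard's duality \cite{Bav}. The idea that several sheets detect more
than one sheet comes from the Floer theory of Lagrangian links
\cite{MS,CGHMSS,PS}. Our treatment of displaceable sets adapts the
proof of the energy-capacity inequality in \cite{HZ}.

\section{Quantum homology and Gromov--Witten invariants}
\label{sec-prel}

\head{Gromov--Witten classes} For a closed symplectic manifold $Z$, a
class $A\in H_2(Z;\Z)$ and $2h-2+m>0$, let
$$I^Z_{h,m,A}:H^*(Z;\C)^{\otimes m}\to H^*(\Mbar_{h,m};\C)$$
be the Gromov--Witten class of genus $h$. We use the following facts,
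for which we refer to \cite{HS,Hi} (see also \cite{FO}).

\begin{itemize}
\item[(G1)] These classes are invariant under deformations of the
symplectic form. If $I^Z_{h,m,A}\neq0$, then for every compatible $J$
the class $A$ is represented by a connected $J$-holomorphic stable map
of arithmetic genus $h$.

\item[(G2)] They satisfy the fundamental class, divisor, splitting and
genus reduction axioms of \cite{KM}.

\item[(G3)] If the stable maps through a collection of points form a
finite set of regular embedded curves, the corresponding invariant is
their signed number.

\item[(G4)] For classes $\gamma_i\in H^*(Y)$ and $\alpha_i\in H^*(X)$
of even degree,
$$\sum_A I^{Y\times X}_{h,m,A}
(\gamma_1\times\alpha_1,\ldots,\gamma_m\times\alpha_m)=
I^Y_{h,m,C}(\gamma_1,\ldots,\gamma_m)\cup
I^X_{h,m,\beta}(\alpha_1,\ldots,\alpha_m),$$
where $A$ runs over the classes projecting to $C$ and to $\beta$. We
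need this only for $h\geq2$ and $m\geq1$.
\end{itemize}

\head{Field summands} We identify homology with cohomology by
Poincar\'e duality. Let $\Lambda$ be the Novikov field of series
$\sum z_iT^{a_i}$ with $z_i\in\C$ and real $a_i\to+\infty$. For a class
$\eta\in\bigoplus_{i\geq1}H^{2i}(X;\C)$ put
$$\Theta_{h,m}(\alpha_1,\ldots,\alpha_m)=\sum_{\beta,\,l}
\frac{T^{\omega(\beta)}}{l!}\,(\pi_l)_*
I^X_{h,m+l,\beta}(\alpha_1,\ldots,\alpha_m,\eta,\ldots,\eta),$$
where $\pi_l:\Mbar_{h,m+l}\to\Mbar_{h,m}$ forgets the last $l$ points.
The $\eta$-deformed quantum product on $H^*(X;\Lambda)$ is defined by
$\int_X(a*b)\cup c=\Theta_{0,3}(a,b,c)$. We call $X$ {\it field-split}
if, for some $\eta$, the algebra $(H^{ev}(X;\Lambda),*)$ contains a
field as a direct summand. For $\eta=0$ this is the condition of
\cite{EP3}; the choice of the Novikov field is immaterial by
\cite[Proposition 2.2]{EP3}.

The {\it quantum Euler class} $\cE\in H^{ev}(X;\Lambda)$ is defined by
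requiring that $\int_X\cE*a$ be the supertrace of quantum
multiplication by $a$. The component of $\Theta_{h,m}$ in
$H^0(\Mbar_{h,m})$ can be evaluated at a rational curve with $h$
nodes. By (G2) it equals
\begin{equation}\label{eq-tqft}
\int_X\cE^h*\alpha_1*\cdots*\alpha_m .
\end{equation}
Write $\nu(a)$ for the smallest exponent of $T$ occurring in
$a\in H^*(X;\Lambda)$. Then $\nu(a*b)\geq\nu(a)+\nu(b)$. The next
lemma is essentially contained in \cite{Ab,HMT,En2}.

\begin{lemma}\label{lem-euler}
Let $e$ be the unity of a field summand $Q$. Then $e*a=0$ for every
odd class $a$. Moreover, there is $c>0$ such that $\cE^h\neq0$ and
$\nu(\cE^h)\leq ch$ for all $h\geq1$.
\end{lemma}

\begin{proof}
If $a$ is odd and $e*a\neq0$, Poincar\'e duality gives an odd class $b$
with $e*a*b\neq0$. This element of $Q$ has square zero, which is
impossible. It follows that $\int_X\cE*e=\dim_\Lambda Q\neq0$. Hence
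$\cE*e$ has an inverse $w$ in $Q$. From $e=\cE^h*w^h$ we get
$\nu(\cE^h)\leq\nu(e)-h\nu(w)$.
\end{proof}

\section{From Gromov--Witten invariants to quasi-states}
\label{sec-fromto}

\head{Admissible quasi-morphisms} The Hamiltonian vector field $v_H$
is defined by $\omega(v_H,\cdot)=-dH$. We write $\phi_H^t$ for its flow
and put
$$m(H)=\int_0^1\max_MH_t\,dt,\qquad \|H\|=m(H)+m(-H).$$
In order to keep track of additive constants we work in the group
$\cG=\cG(M)=\tHam(M)\times\R$. A Hamiltonian $H$ defines the element
$$[H]=\Big(\phi_H,\ \frac1{\vol(M)}\int_0^1\!\!\int_MH_t\,\omega^n dt\Big).$$
Concatenation of Hamiltonians corresponds to multiplication in $\cG$,
and $-H_{1-t}$ represents $[H]^{-1}$. The conjugates of $[H]$ are the
elements $[H\circ\varphi]$ with $\varphi\in\Ham(M)$. A
reparametrization of time changes neither $[H]$ nor $m(H)$. If $H$ and
$H'$ have disjoint supports, or are autonomous and Poisson-commute,
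then $[H][H']=[H+H']=[H'][H]$.

We say that a Hamiltonian $P$ {\it $N$-displaces} an open set $U$ if
$$(\phi_P^1)^p(U)\cap U=\emptyset\quad\text{for }p=1,\ldots,N.$$
For any $N$, every point has an $N$-displaceable neighborhood.

Fix $L>0$. A homogeneous quasi-morphism $\lambda:\cG\to\R$ is called
{\it $L$-admissible} if it has the following three properties.

\begin{itemize}
\item[(a)] $\lambda[H]\leq m(H)$ for every $H$.
\item[(b)] $\lambda[F]\leq\|P\|$ whenever $m(F)\leq L$ and $F$ is
supported in an open set which is $1$-displaced by $P$.
\item[(c)] Every point has a neighborhood $U$ such that $\lambda[F]=0$
for all $F$ supported in $U$.
\end{itemize}

\begin{lemma}\label{lem-adm}
If a finite cover of $M$ has an $L$-admissible quasi-morphism for every
$L>0$, then conclusions (A) and (B) hold for $M$.
\end{lemma}

\begin{proof}
Pulling Hamiltonians back to the cover gives a homomorphism between
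the groups $\cG$. Composition with it clearly preserves (a) and (b). It
preserves (c) because the pull-back of a Hamiltonian with small support
is a sum of Hamiltonians with small disjoint supports. So we may assume
that the cover is $M$ itself.

Let $\lambda$ be $L$-admissible, with defect $D$. We claim that
\begin{equation}\label{eq-stab}
\lambda[H]-\lambda[H']\leq m(H-H').
\end{equation}
Indeed, $[H]=[H']y$, where $y$ is represented by
$(H_t-H'_t)\circ\phi^t_{H'}$. Hence $[H]^k=[H']^ky_k$, where $y_k$ is a
product of $k$ conjugates of $y$. By (a),
$\lambda(y_k)\leq k\,m(H-H')$. Thus
$k\lambda[H]\leq k\lambda[H']+k\,m(H-H')+D$, and we let $k\to\infty$.

Property (a), applied to the constants $\pm r$, gives $\lambda[r]=r$.
Since constants are central, $\lambda(\phi,r)=\lambda(\phi,0)+r$. Put
$\mu(\phi)=-\vol(M)\lambda(\phi,0)$. This homogeneous quasi-morphism is
stable by \eqref{eq-stab} and locally Calabi by (c). For autonomous $F$
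we have $\zeta_\mu(F)=\lambda[F]$. This functional is $\Ham$-invariant
and additive on commuting functions. By \eqref{eq-stab} it is monotone
and $1$-Lipschitz in the uniform norm. Hence it is $\R$-homogeneous and
extends to a symplectic quasi-state, which is non-linear by (c).

Inequality \eqref{eq-pb} follows as in \cite{EPZ}. For $r>0$ the
element $[rF][rG]$ is represented by $rF+rG\circ\phi_F^{-rt}$. This
differs from $r(F+G)$ by at most $r^2t\max|\{F,G\}|$. Therefore the
left-hand side of \eqref{eq-pb} is at most
$D/r+\frac r2\max|\{F,G\}|$, and we minimize over $r$. This proves (B).

Now choose such a quasi-state $\zeta_L$ for each integer $L\geq1$. Let
$\zeta$ be their pointwise limit along a non-principal ultrafilter. It
is a $\Ham$-invariant symplectic quasi-state. Suppose that $F$ is
smooth, $|F|\leq1$, and $P$ displaces a neighborhood of its support.
Then (b), applied to $\pm LF$, gives $|\zeta_L(F)|\leq\|P\|/L$. So
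$\zeta(F)=0$, and by uniform approximation $\zeta$ has the vanishing
property. Finally, $f\mapsto\zeta(F\circ f)$ is a bounded function on
the group $\Symp_0(M)/\Ham(M)$, which is abelian \cite{Ban}. Applying
an invariant mean to it we get a quasi-state as in (A).
\end{proof}

\head{The criterion} Let $S_g$ be a closed oriented surface of genus
$g$, and give $S_g\times M$ a product symplectic form. For
$A\in H_2(S_g\times M;\Z)$ write $\omega(A)$ for the area of its
projection to $M$. Let $N\geq1$ be an integer and let $\kappa>0$.

\medskip\noindent
{\bf Condition $GW(N,\kappa)$:} For every $g\geq2$ there is a non-zero
class $I^{S_g\times M}_{h,m,A}$ such that $A$ projects to $N[S_g]$ and
$$h\leq\kappa Ng,\qquad\omega(A)\leq\kappa Ng.$$

\begin{thm}\label{thm-criterion}
Assume that $M$ satisfies $GW(N,\kappa)$. Then for every $L>0$ there is
an $L$-admissible quasi-morphism $\lambda$ of defect at most
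$4\kappa(1+4L)$, such that $\lambda[F]=0$ whenever $F$ is supported in
an $N$-displaceable open set. In particular (A) and (B) hold for $M$,
and if $N=1$ then $\mu$ is a Calabi quasi-morphism.
\end{thm}

The proof has an algebraic part and a geometric part.

\begin{lemma}\label{lem-HB}
Let $\cG$ be a group and let $\rho:\cG\to[-\infty,\infty)$ be
conjugation invariant, with $\rho(xy)\leq\rho(x)+\rho(y)$. Assume that
for some $C>0$ we have $\rho(x)\geq-Cg$ whenever $x$ is a product of
$g\geq2$ commutators. Then there is a homogeneous quasi-morphism
$\lambda\leq\rho$ of defect at most $4C$.
\end{lemma}

\begin{proof}
The function $\rho$ is finite, since
$\rho(x)+\rho(x^{-1})\geq\rho(1)\geq-2C$. Let $V$ be the real vector
space with basis $\langle x\rangle$, $x\in\cG$, and put
$\partial(y,z)=\langle y\rangle+\langle z\rangle-\langle yz\rangle$.
For $v\in V$ let $q(v)$ be the infimum of
$\sum a_j\rho(x_j)+2C\sum|b_i|$ over all representations
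$$v=\sum a_j\langle x_j\rangle+\sum b_i\,\partial(y_i,z_i),
\qquad a_j\geq0,\ b_i\in\R.$$
Such representations exist, because
$-\langle x\rangle=\langle x^{-1}\rangle-\partial(x,x^{-1})-\partial(1,1)$.

We claim that $q(0)\geq0$. Otherwise some representation of $0$ has
negative cost. Its coefficients satisfy a finite system of linear
equations over $\mathbb Q$, so we may perturb them to rational numbers
and clear denominators. We obtain
$$\sum_{j=1}^k\langle x_j\rangle=\sum_{i=1}^\tau\pm\partial(y_i,z_i),
\qquad\sum_{j=1}^k\rho(x_j)+2C\tau<0,$$
where necessarily $k,\tau\geq1$. Take $\tau$ triangles with sides
labelled $y_i,z_i,y_iz_i$, oriented according to the signs, and glue
the cancelling sides in pairs. The result is a compact oriented
surface whose boundary edges are labelled by the $x_j$. It has at most
$3\tau$ edges, so the genera of its components add up to at most
$2\tau$. The labels define a homomorphism from the fundamental group of
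each component to $\cG$. Hence a product of conjugates of the $x_j$, in
some order, is a product of $2\tau$ commutators. This gives
$\sum\rho(x_j)\geq-2C\tau$, a contradiction.

Thus $q$ is a finite sublinear functional. By the Hahn--Banach theorem
there is a linear functional $f\leq q$. It satisfies
$f\langle x\rangle\leq\rho(x)$ and $|f(\partial(y,z))|\leq2C$. Its
homogenization $\lambda(x)=\lim f\langle x^k\rangle/k$ is at most
$\rho(x)$ by subadditivity. Homogenization at most doubles the defect
\cite[Section 2.4]{Ca}.
\end{proof}

We call the following elements of $\cG(M)$ {\it elementary}, and assign
a {\it price} to each of them.

\begin{itemize}
\item[I.] Any element $[H]$, with price $m(H)$.
\item[II.] An element $[F]$ such that $m(F)\leq L$ and $F$ is supported
in an open set which is $1$-displaced by $P$, with price $\|P\|$.
\item[III.] An element $[F]$ such that $F$ is supported in an open set
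which is $N$-displaced by $P$, with price $\|P\|$.
\end{itemize}

\begin{prop}\label{prop-key}
Assume that $M$ satisfies $GW(N,\kappa)$. Let $x_1,\ldots,x_k$ be
elementary, with prices $r_1,\ldots,r_k$. If $x_1\cdots x_k$ is a
product of $g\geq2$ commutators, then
$$r_1+\cdots+r_k\geq-\kappa(1+4L)g.$$
\end{prop}

The proposition is proved in the next section.

\begin{proof}[Proof of Theorem~\ref{thm-criterion}]
Let $\rho(x)$ be the infimum of the total price over all factorizations
of $x$ into elementary elements. This function is subadditive and
conjugation invariant. By Proposition~\ref{prop-key} and
Lemma~\ref{lem-HB}, there is a homogeneous quasi-morphism
$\lambda\leq\rho$ with the required defect. Elements of types I and II
give (a) and (b). If $[F]$ is of type III, then so is $[F]^k$ for every
$k\in\Z$, with the same price. Hence $k\lambda[F]\leq\|P\|$ for all
$k\in\Z$, and $\lambda[F]=0$. In particular (c) holds. It remains to
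apply Lemma~\ref{lem-adm}.
\end{proof}

\section{Proof of the commutator inequality}\label{sec-key}

\head{Connections} Let $\theta$ be a $1$-form on a surface $S$ with
values in $C^\infty(M)$. View it as a $1$-form on $S\times M$ and put
$\Omega=\omega-d\theta$. The {\it horizontal distribution} is the
$\Omega$-orthogonal complement of $TM$. If $\theta=H'ds+Hdt$ in local
coordinates, it is spanned by $\partial_s+v_{H'}$ and $\partial_t+v_H$.
Write $\omega^{vert}$ for the $2$-form which equals $\omega$ on $TM$
and has the horizontal distribution as its kernel. Then
\begin{equation}\label{eq-curv}
\Omega=\omega^{vert}-R,\qquad
R=\big(\partial_sH-\partial_tH'+\omega(v_{H'},v_H)\big)\,ds\wedge dt .
\end{equation}
We call $\theta$ {\it flat} if $R=0$.

\begin{lemma}\label{lem-flat}
Let $H^1,\ldots,H^k$ be Hamiltonians which vanish for $t$ near $0$ and
$1$. Assume that $[H^1]\cdots[H^k]$ is a product of $g$ commutators.
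Then on the complement of $k$ disjoint discs $D_j\subset S_g$ there is
a flat form $\theta$ which equals $H^j_tdt$ near $\partial D_j$. Here
$t\in\R/\Z$ runs along $\partial D_j$ in the positive direction.
\end{lemma}

\begin{proof}
Remove one more disc $D_0$. The remaining surface is a disc with $2g+k$
bands attached. Each $\partial D_j$ with $j\geq1$ runs once over its own
band, and $\partial D_0$ reads the standard relator of the surface with
$k$ holes. Put $\theta=0$ on the central disc. On each band put
$\theta=H_tdt$, where $t$ is the lengthwise coordinate. Here $H=H^j$ on
the band of $D_j$, and on the other $2g$ bands $H$ represents the
corresponding entry of the commutators and vanishes near the ends. This
form is flat. Near $\partial D_0$ it equals $W_tdt$, where $W$ is a
concatenation of these Hamiltonians and their reverses with $[W]=1$.

The flow of $W$ is a contractible loop. Extend it to a smooth map
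$D_0\to\Ham(M)$, $z\mapsto f_z$, independent of the radial coordinate
near the boundary. The derivative $df_z\circ f_z^{-1}$ takes values in
Hamiltonian vector fields \cite{Ban}. Let $\theta_0$ be the form given
by their Hamiltonians with zero mean. Its horizontal distribution is
integrable, with leaves $z\mapsto(z,f_z(x))$. So $R$ is constant on
each fiber. By \eqref{eq-curv} it has zero mean, hence vanishes. Near
$\partial D_0$ the difference $W_tdt-\theta_0$ is a closed real
$1$-form with zero period. Extend it to an exact form on $D_0$ and add
it to $\theta_0$.
\end{proof}

\head{Starting the proof of Proposition~\ref{prop-key}} Fix a
compatible almost complex structure $J_M$ on $M$, and use the
associated metric. Apply Lemma~\ref{lem-flat} to the Hamiltonians
representing $x_1,\ldots,x_k$. If $x_j$ is of type II or III, with data
$F,P,U$, we first reparametrize time so that $F$ is supported in
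$0<t<1/2$ and $P$ is supported in $1/2<t<1$. Both are extended
periodically in $t$. Put $p_0=1$ for type II and $p_0=N$ for type III.

\begin{lemma}\label{lem-delta}
There is $\delta>0$ with the following property. Let $a\in[0,1]$, let
$1\leq p\leq p_0$ be an integer, and let $x:\R/p\Z\to M$ be a smooth
loop with
$$\int_0^p|\dot x-v_{aF_t+P_t}(x)|^2\,dt<\delta .$$
Then $F_t(x(t))=0$ for all $t$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $\delta\to0$. They are bounded
in $W^{1,2}$, so a subsequence converges uniformly to a $p$-periodic
orbit $x$ of some Hamiltonian $aF+P$. After an integer shift of time,
$x(t_0)$ lies in the support of $F$ for some $t_0\in[0,1/2]$. The flow
of $aF$ preserves $U$ and fixes its complement pointwise. Hence $x(0)$
and $x(1/2)$ lie in $U$. By induction, $x(i)\in(\phi^1_P)^i(U)$ for
$1\leq i\leq p$, and these sets are disjoint from $U$. This contradicts
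$x(p)=x(0)$.
\end{proof}

\head{Filling the discs} We extend $\theta$ over each $D_j$. It will
vanish outside a collar of $\partial D_j$ with oriented coordinates
$(s,t)$, where $s$ increases towards $\partial D_j$. The cut-off
functions below are constant near the ends of the indicated intervals.

For $x_j=[H]$ of type I, take the collar $[0,1]\times\R/\Z$. Put
$\theta=b(s)H_tdt$, where $b$ increases from $0$ to $1$. Then
$R=b'(s)H_t\,ds\wedge dt$.

For types II and III, choose $\ell\geq1$ such that
\begin{equation}\label{eq-ell}
\ell\geq2N\,m(F)/\delta .
\end{equation}
Note that $m(F)\geq0$, since $F$ vanishes outside $U$. On the collar
$[0,\ell+2]\times\R/\Z$ put
$$\theta=\big(a(s)F_t+b(s)P_t\big)\,dt,\qquad\text{so that}\qquad
R=\big(a'(s)F_t+b'(s)P_t\big)\,ds\wedge dt .$$
Here $b$ increases from $0$ to $1$ on $[0,1]$, equals $1$ on
$[1,\ell+1]$, and decreases to $0$ on $[\ell+1,\ell+2]$. The function
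$a$ equals $0$ on $[0,1]$ and $1$ on $[\ell+1,\ell+2]$, and satisfies
$0\leq a'\leq2/\ell$.

\head{The holomorphic curve} Choose a complex structure on $S_g$ for
which $s+it$ is holomorphic on every collar. Let $J$ be its lift on the
horizontal distribution and $J_M$ on $TM$. The projection
$S_g\times M\to S_g$ is then holomorphic. Let $\sigma$ be a
sufficiently large area form on $S_g$. Then $J$ is compatible with
$\Omega+\sigma$, and the forms $\omega-\tau\,d\theta+\sigma$,
$\tau\in[0,1]$, are all symplectic. By $GW(N,\kappa)$ and (G1) there is
a $J$-holomorphic stable map $u$ of genus $h$ in the class $A$.

Its vertical energy $E=\int u^*\omega^{vert}$ has a non-negative
integrand. Since $\Omega$ is cohomologous to $\omega$, formula
\eqref{eq-curv} gives
\begin{equation}\label{eq-energy}
E=\omega(A)+\int u^*R .
\end{equation}
Components of $u$ which lie in fibers contribute nothing to
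$\int u^*R$. The normalizations of the other components form an
$N$-sheeted branched cover of $S_g$. By the Riemann--Hurwitz formula,
its total ramification is at most $2h$. Let $B_j$ be the ramification
over $D_j$, and let $E_j$ be the vertical energy over $D_j$. We claim
that
\begin{equation}\label{eq-disc}
\int_{u^{-1}(D_j\times M)}u^*R\ \leq\ Nr_j+2LB_j+E_j .
\end{equation}

For type I the left-hand side is at most $N\,m(H)=Nr_j$. Consider
types II and III. The term $b'P_t$ contributes at most
$N(m(P)+m(-P))=Nr_j$. To estimate the other term, note that for all but
finitely many $s\in[1,\ell+1]$ the part of the curve over
$\{s\}\times\R/\Z$ consists of loops $x:\R/p\Z\to M$ whose periods add
up to $N$. Summing over these loops, put
$$\Phi(s)=\sum_x\int_0^pF_t(x(t))\,dt,\qquad
\epsilon(s)=\sum_x\int_0^p|\dot x-v_{a(s)F_t+P_t}(x)|^2\,dt .$$
The term $a'F_t$ contributes $\int a'(s)\Phi(s)\,ds$. Each local sheet
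$x(s,t)$ of the curve satisfies
$\partial_sx+J_M(\partial_tx-v_{aF+P})=0$, so its vertical energy
density is $|\partial_tx-v_{aF+P}|^2$. Therefore
$\int\epsilon(s)\,ds\leq E_j$.

The set $\{\epsilon\geq\delta\}$ has measure at most $E_j/\delta$, and
$\Phi\leq N\,m(F)$ everywhere. By \eqref{eq-ell}, this set contributes
at most
$$\frac2\ell\cdot N\,m(F)\cdot\frac{E_j}\delta\leq E_j .$$
Now let $\epsilon(s)<\delta$. By Lemma~\ref{lem-delta}, only loops of
period greater than $p_0$ contribute to $\Phi(s)$. For type III there
are none. For type II, observe that the circle $\{s\}\times\R/\Z$ bounds
a disc inside $D_j$. The monodromy of the cover along it is thus a
product of at most $B_j$ transpositions, and moves at most $2B_j$
sheets. So the periods greater than $1$ add up to at most $2B_j$, and
$\Phi(s)\leq2B_jL$. Since $\int a'=1$, this proves \eqref{eq-disc}.

\head{The end of the proof} Outside the discs $R=0$. Adding the
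inequalities \eqref{eq-disc} and substituting into \eqref{eq-energy} we
get
$$E\leq\omega(A)+N\sum r_j+4Lh+E .$$
Hence $\sum r_j\geq-(\omega(A)+4Lh)/N\geq-\kappa(1+4L)g$. \qed

\section{Products}\label{sec-products}

In this section and the next, $X$ is field-split and $c$ is the
constant from Lemma~\ref{lem-euler}.

\begin{lemma}\label{lem-lift}
Let $Y$ be a closed symplectic manifold, $h\geq2$ and $m\geq1$. Assume
that $I^Y_{h,m,C}(\gamma_1,\ldots,\gamma_m)$ is a non-zero class of top
degree, for some even classes $\gamma_i$. Then $Y\times X$ has a
non-zero Gromov--Witten class of genus $h$ in a class $A$ which
projects to $C$ and whose projection to $X$ has area at most $ch$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-euler} there is $\alpha\in H^{ev}(X;\C)$ such that
the series $\int_X\cE^h*\alpha$ has a non-zero term with exponent at
most $ch$. By \eqref{eq-tqft}, there are $l\geq0$ and a class $\beta$
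of area at most $ch$ such that, for
$$\xi=I^X_{h,m+l,\beta}(1,\ldots,1,\alpha,
\underbrace{\eta,\ldots,\eta}_l),$$
the class $(\pi_l)_*\xi$ has a non-zero component of degree $0$. The
fundamental class axiom and the projection formula give
$$\int_{\Mbar_{h,m+l}}
I^Y_{h,m+l,C}(\gamma_1,\ldots,\gamma_m,1,\ldots,1)\cup\xi=
\int_{\Mbar_{h,m}}I^Y_{h,m,C}(\gamma_1,\ldots,\gamma_m)\cup
(\pi_l)_*\xi\neq0.$$
The lemma now follows from (G4).
\end{proof}

\head{Curves in $S_g\times\Sigma$} Let $Y=S_g\times\Sigma$ with
$g\geq2$. This is a minimal four-manifold; denote its canonical class
by $K$. For a class $C$ with $C^2>0$ put
$$h=1+\tfrac12(C^2+K\cdot C),\qquad d=\tfrac12(C^2-K\cdot C),$$
and assume $d\geq0$. For generic $J$, the connected stable maps of
genus $h$ in the class $C$ through $d$ generic points form a finite set
of regular embedded curves \cite{Ta,Mc2}. Let $n_C$ be their signed
number. Suppose that $C$ has degree $N>0$ over $S_g$, and let
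$\gamma\in H^2(Y)$ be the pull-back of the generator of $H^2(S_g)$. By
(G3) and the divisor axiom, $I^Y_{h,d+1,C}(pt,\ldots,pt,\gamma)$ is a
class of top degree with integral $Nn_C$. We use two known
computations.

\begin{itemize}
\item[(i)] Let $\Sigma$ have genus $g'\geq2$. Then $Y$ is a minimal
surface of general type with a smooth connected canonical divisor. For
$$C=K=(2g'-2)[S_g]+(2g-2)[\Sigma]$$
we have $d=0$, $h=1+2(2g'-2)(2g-2)$ and $n_C=\pm1$ \cite{Ta,LP}.

\item[(ii)] Let $\Sigma=\SP^2$ and $C=N[S_g]+g[\SP^2]$ with $N\geq1$.
Then $d=N+g$ and $h=2Ng-N-g+1$. Taubes' Gromov invariant of $C$ equals
$\pm(N+1)^g$, by the wall-crossing formula of Li and Liu
\cite{LL1,LL2}. Since $b^+(Y)=1$ and $C^2>0$, the light cone lemma
shows that all the curves it counts are connected \cite{Mc2}. So
$n_C=\pm(N+1)^g$.
\end{itemize}

\begin{prop}\label{prop-products}
(1) $X$ satisfies $GW(1,\kappa)$ for some $\kappa$.

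\noindent
(2) If $\Sigma$ has genus $g'\geq2$, every manifold deformation
equivalent to $\Sigma\times X$ satisfies $GW(2g'-2,\kappa)$ for some
$\kappa$.

\noindent
(3) There is $\kappa$, depending only on $X$, such that for every
$N\geq1$ the product of $X$ with the sphere of area $\pi N$ satisfies
$GW(N,\kappa)$.
\end{prop}

\begin{proof}
(1) The identity is the only stable map of genus $g$ and degree one to
$S_g$, and it is regular. Apply Lemma~\ref{lem-lift} to
$I^{S_g}_{g,1,[S_g]}(pt)$. We may take $\kappa=\max(1,c)$.

(2) Apply Lemma~\ref{lem-lift} to (i). The genus $h$ is linear in $g$,
and the area is at most $(2g-2)\,{\rm area}(\Sigma)+ch$. This proves
the claim for a product form $\omega$. Let $\omega'$ be deformation
equivalent to $\omega$. By (G1) the same class $A$ has a non-zero
invariant for $\omega'$. Fix $J_M$ compatible with $\omega$. By (G1),
applied to a product almost complex structure, the projection of $A$
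to $\Sigma\times X$ is represented by a $J_M$-holomorphic curve. Hence
$\omega'(A)\leq c'\omega(A)$, with $c'$ independent of $g$.

(3) Apply Lemma~\ref{lem-lift} to (ii). Here $h\leq2Ng$, and the area
is at most $\pi Ng+ch$. We may take $\kappa=\pi+2c$.
\end{proof}

Theorem~\ref{thm-main} for $\Sigma\neq\T^2$ now follows from
Theorem~\ref{thm-criterion} and Lemma~\ref{lem-adm}. (For
$\Sigma=\SP^2$, rescale the form on $\Sigma\times X$ so that the sphere
has area $\pi$.)

\section{The case of the torus}\label{sec-torus}

For $\Sigma=\T^2$ we have no curves as in (i) or (ii). Instead we lift
Hamiltonians to $\R^2\times X$, cut them off, and regard them as
Hamiltonians on the product of $X$ with a large sphere. This works
because the constant in Proposition~\ref{prop-products}(3) does not
depend on the size of the sphere. After rescaling we may assume that
$\T^2=\R^2/\Z^2$ with the standard form.

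\begin{prop}\label{prop-torus}
For every $L>0$ the manifold $\T^2\times X$ has an $L$-admissible
quasi-morphism.
\end{prop}

Together with Lemma~\ref{lem-adm}, this completes the proof of
Theorem~\ref{thm-main}.

\head{The construction} For a large integer $k$, let $\SP_k$ be the
sphere of area $\pi k^8$. Identify the complement of a point in it with
the disc $\{z\in\R^2:|z|<k^4\}$. Apply
Proposition~\ref{prop-products}(3) and Theorem~\ref{thm-criterion} with
$N=k^8$. We get $L$-admissible quasi-morphisms $\lambda_k$ on
$\cG(\SP_k\times X)$ whose defects are at most some $D$ independent of
$k$.

Fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,-1]$
and to $0$ on $[0,\infty)$. Put
$$R_i=k^4-ik,\qquad\chi_i(z)=\chi(|z|-R_i),\qquad i=1,\ldots,k.$$
For a Hamiltonian $H$ on $\T^2\times X$, let $\widetilde H$ be its lift
to $\R^2\times X$. Define
$$\lambda(H)=\lim_k\frac1k\sum_{i=1}^k\lambda_k[\chi_i\widetilde H],$$
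where the limit is taken along a fixed non-principal ultrafilter. The
terms are bounded in absolute value by $\max|H|$. Cutting off commutes
with concatenation and with time reversal. Hence $\lambda$ is additive
under concatenation up to an error $D$, is multiplied by $l$ under
$l$-fold repetition, and changes sign under reversal.

\head{Homotopy invariance} We first show that $\lambda(W)=0$ if
$[W]=1$. Choose a smooth family $W^s$, $s\in[0,1]$, with $W^0=0$,
$W^1=W$ and $[W^s]=1$ for all $s$.

Recall the variation formula. For a family of Hamiltonians $H^s$ with
$H^0=0$, the isotopy $s\mapsto\phi^1_{H^s}$ is generated by
\begin{equation}\label{eq-var}
V_s=\int_0^1(\partial_sH^s_t)\circ\phi^t_{H^s}\circ
(\phi^1_{H^s})^{-1}\,dt .
\end{equation}
This isotopy is homotopic with fixed ends to the flow of $H^1$.
Comparing mean values we see that $[V]=[H^1]$. For the family $W^s$ on
$\T^2\times X$, the isotopy is constant and each $V_s$ has zero mean.
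So in that case $V_s=0$.

Let $V^i$ be given by \eqref{eq-var} for the family
$\chi_i\widetilde W^s$. Then $|V^i|\leq\max|\partial_sW^s|$. The
$\R^2$-component of the vector field of $\chi_i\widetilde W^s$ is
bounded by a constant $c_0$ independent of $k,i,s$. A trajectory which
ends in $\{|z|<R_i-1-c_0\}$ therefore stays in $\{\chi_i=1\}$, and is a
lift of a trajectory of $W^s$. So $V^i$ vanishes on this region. It
also vanishes on $\{|z|>R_i\}$. For $k>c_0+1$ the supports of
$V^1,\ldots,V^k$ are thus disjoint, and
$$\Big|\sum_{i=1}^k\lambda_k[\chi_i\widetilde W]\Big|=
\big|\lambda_k[V^1+\cdots+V^k]\big|\leq\max|\partial_sW^s| .$$
Dividing by $k$ we get $\lambda(W)=0$.

Now let $[H]=[H']$. Apply this to the concatenation of $l$ copies of
$H$ with $l$ reversed copies of $H'$. We obtain
$l\,|\lambda(H)-\lambda(H')|\leq D$ for all $l$. Thus $\lambda$
descends to a homogeneous quasi-morphism on $\cG(\T^2\times X)$.

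\head{Property (a)} The support of $1-\chi_i$ lies in a disc in $\SP_k$
of area at most $2\pi k^4(k^2+1)$. For large $k$ this is less than
$1/k$ of the total area, so the disc has $k$ disjoint images under
$\Ham(\SP_k)$. The corresponding copies of $1-\chi_i$ commute, and
their sum is at most $1$. Hence $0\leq k\lambda_k[1-\chi_i]\leq1$, that
is,
$$1-1/k\leq\lambda_k[\chi_i]\leq1.$$
Let $f(t)$ be any smooth function with $f(t)\geq\max H_t$. By
\eqref{eq-stab},
$$\lambda_k[\chi_i\widetilde H]\leq\lambda_k[f(t)\chi_i]=
\lambda_k[\chi_i]\int_0^1f\,dt .$$
Therefore $\lambda[H]\leq\int_0^1f\,dt$, which gives (a).

\head{Property (b)} Let $F,U,P$ be as in (b), and normalize $P$ to have
zero mean. Put $P'=\chi(|z|-k^4+1)\widetilde P$. Then $\|P'\|\leq\|P\|$
and $m(\chi_i\widetilde F)\leq m(F)\leq L$. The Hamiltonian
$\chi_i\widetilde F$ is supported in the part of the preimage of $U$
where $|z|<R_1+1$. For large $k$, the flows of $P'$ and $\widetilde P$
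agree on this set for $t\in[0,1]$, so $P'$ displaces it. Hence
$\lambda_k[\chi_i\widetilde F]\leq\|P\|$, and (b) follows.

\head{Property (c)} Let $F$ be supported in $\Delta\times X$, where
$\Delta\subset\T^2$ is a disc of radius $1/4$. Then $\chi_i\widetilde F$
is a finite sum of Hamiltonians with disjoint supports, each contained
in $\Delta'\times X$ for a lift $\Delta'$ of $\Delta$. A lune of angle
$2\pi/(N+1)$ in $\SP_k$ has area greater than $1$ and is $N$-displaced
by a rotation. A Hamiltonian diffeomorphism moves $\Delta'$ into this
lune. So $\Delta'\times X$ is $N$-displaceable, and $\lambda_k$
vanishes on each summand by Theorem~\ref{thm-criterion}. Hence
$\lambda[F]=0$. This proves Proposition~\ref{prop-torus}. \qed

\section{Examples}\label{sec-examples}

\begin{proof}[Proof of Corollary~\ref{cor-four}]
Field-split manifolds satisfy (A) and (B), by
Proposition~\ref{prop-products}(1) and Theorem~\ref{thm-criterion}. If
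$M$ is not minimal, it is a one point blow-up, and hence field-split
\cite{Us}. If $M$ is minimal, the given sphere has non-negative
self-intersection. By \cite{Mc1}, $M$ is then either the standard
$\C P^2$ or an $\SP^2$-bundle with symplectic fibers over a closed
surface $\Sigma$. By \cite{LM}, the form on such a bundle is determined
up to symplectomorphism by its cohomology class. If $M=\C P^2$ or
$\Sigma=\SP^2$, then $M$ is toric, and hence field-split.

If $\Sigma$ has positive genus, pull the bundle back to a connected
double cover $\Sigma'\to\Sigma$. It becomes smoothly trivial. The class
of the lifted form has positive square and is positive on the fiber, so
it is the class of a product form. By \cite{LM} the cover is
symplectomorphic to $\Sigma'\times\SP^2$, and Theorem~\ref{thm-main}
applies with $X=\SP^2$.
\end{proof}

In higher dimensions Theorem~\ref{thm-main} applies to the product of
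any surface with any toric manifold. It also applies to the blow-up of
$\Sigma\times Z$ along $\Sigma\times\{point\}$, with a product form, for
every closed symplectic manifold $Z$ of dimension at least four. We
conclude by checking that in positive genus these manifolds lie outside
the scope of the earlier criterion.

\begin{prop}\label{prop-nofield}
Let $\Sigma$ have positive genus. Let $M$ be either a product
$\Sigma\times X$ or a ruled surface over $\Sigma$. Then $M$ is not
field-split.
\end{prop}

\begin{proof}
Choose a compatible $J$ for which $M\to\Sigma$ is holomorphic. Every
stable map of genus zero lies in a fiber. So in a genus zero invariant,
a class $a$ pulled back from $\Sigma$ can be moved from one marked
point to another. The fundamental class axiom then gives $a*y=a\cup y$
for all $y$, whatever the deformation $\eta$.

Suppose that $e$ is the unity of a field summand. By
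Lemma~\ref{lem-euler}, $a\cup e=0$ for all $a\in H^1(\Sigma)$. By the
Leray--Hirsch theorem, $H^*(M)$ is a free module over $H^*(\Sigma)$.
Hence $e=a\cup b\cup y=a*b*y$ for some $a,b\in H^1(\Sigma)$ and some
$y$. But then $e=e*e=0$, a contradiction.
\end{proof}

\end{document}
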